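# Nonlinear stability of the three-dimensional electron gas with Coulomb interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the homogeneous electron gas in $\mathbb R^3$ is nonlinearly asymptotically stable, under small neutral perturbations, for the Hartree equation with the unscreened Coulomb interaction. The result covers the Fermi sea and the Fermi–Dirac, Bose and Boltzmann equilibria, for every repulsive coupling. At positive temperature the electric energy tends to zero and the perturbation scatters. At zero temperature the perturbation splits into free particles and an undamped plasmon.

## 1. Introduction

We study
$$i\partial_t\gamma=[-\Delta+V,\gamma],\qquad -\Delta V=g(\rho_\gamma-\rho_0),\qquad x\in\mathbb R^3,\quad g>0, \tag{1.1}$$
near $\gamma_f=f(-i\nabla)$, where $\rho_0=(2\pi)^{-3}\int f$ and $f(\xi)=f_0(|\xi|^2)$. We treat two cases.

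* **Cold case:** $f=\mathbf 1_{|\xi|\le1}$. Since $g$ is arbitrary, scaling gives every density.
* **Thermal case:** $f_0(y)\ge ce^{-y/\theta}$ and $|f_0^{(n)}(y)|\le C_ne^{-y/\theta}$ for some $\theta>0$ and all $n\ge0$. This includes the Fermi–Dirac, Bose (with negative chemical potential) and Boltzmann distributions at any temperature.

### Previous results

Lewin and Sabin [LS1, LS2] formulated the stability problem and solved it in dimension two for short-range interactions $w$. Higher dimensions were treated by Chen, Hong and Pavlović [CHP] and by Collot and de Suzzoni [CS]. Hadama [H] included the Fermi sea, for finite measures $w$ satisfying a Penrose condition. Borie, Hadama and Sabin [BHS] reached the optimal Sobolev and Schatten exponents. Phase mixing was proved in [Y, S], and with a small exchange term in [NY2].

All these results require $\hat w$ to be bounded and the dielectric function to stay away from zero. Both conditions fail for the Coulomb interaction, which produces plasma oscillations (plasmons). To my knowledge, the existing stability results for (1.1) concern only the linearized equation: see Nguyen and You [NY1], Bian, Grenier, Lafleche and Nguyen [BGLN], and, with exchange, Dan [D]. The nonlinear problem is described as a major open problem in [BHS]. For the classical unscreened Vlasov–Poisson system in the whole space, nonlinear stability is known for the heavy-tailed Poisson equilibrium [IPWW, IN].

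### The result

We identify an operator with its momentum kernel $A(\xi,\eta)$ and put
$$k=\xi-\eta,\qquad E=|\xi|^2-|\eta|^2 .$$
A *symbol* $n(\xi,\eta)$ acts by multiplying the kernel. For example, $e^{-itE}A=e^{it\Delta}Ae^{-it\Delta}$. A function $W(x)$ is identified with its multiplication operator, whose kernel is $(2\pi)^{-3/2}\hat W(k)$. The density is given by
$$\widehat{\rho(A)}(k)=(2\pi)^{-3/2}\int A(\eta+k,\eta)\,d\eta,\qquad\text{so that}\qquad \langle\rho(nA),W\rangle=\langle A,\bar nW\rangle_{\mathfrak S^2}.$$
Here $\mathfrak S^2$ is the Hilbert–Schmidt class. Let $\|A\|_{\mathcal H}=\|\langle\xi\rangle A\|_{\mathfrak S^2}$. The rotation fields $\Omega=x\times\nabla$ act on operators by commutators. For any norm we write $\|u\|_{Y,n}=\sum_{|\alpha|\le n}\|\Omega^\alpha u\|_Y$.

Let $h=\sqrt f$, also viewed as the operator $h(-i\nabla)$. We describe the data by $Z_0=Z_0^*$ and $X_0$ in $\mathcal H$:

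* cold case: $\gamma_0=\gamma_f+Z_0$ and $\gamma_0-\gamma_0^2=X_0X_0^*$;
* thermal case: $\gamma_0=(h+Z_0)^2$ and $X_0=0$.

With $Q_0=\gamma_0-\gamma_f$, the initial values of $V$ and $\partial_tV$ are
$$V_0=g|k|^{-2}\rho(Q_0),\qquad V_1=-ig|k|^{-2}\rho(EQ_0).$$

Section 3 defines a cutoff $K$, the plasmon frequency $\omega(|k|)$ and, in the cold case, a threshold $\kappa>0$. Put $\Pi=\mathbf 1_{|k|\le K}$. In the thermal case let $\varpi=1$. In the cold case let $\varpi=1+\big||k|-\kappa\big|^{-\beta}$, for any fixed $\beta\in(0,\frac12)$. Define
$$\varepsilon=\|\varpi Z_0\|_{\mathcal H,3}+\|X_0\|_{\mathcal H,3}+\|\varpi\Pi V_0\|_{L^2,3}+\|\varpi\Pi V_1\|_{L^2,3}.$$

A *solution* consists of a real $V\in C([0,\infty);H^2)$ and $\gamma=U_V\gamma_0U_V^*$ satisfying the Poisson equation in (1.1). Here $U_V$ is the propagator of $-\Delta+V$.

**Theorem.** *In both cases, and for every $g>0$, there is $\varepsilon_0>0$ with the following property. If $\varepsilon\le\varepsilon_0$, then (1.1) has a unique global solution, and $Q=\gamma-\gamma_f$ satisfies*
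$$\sup_{t\ge0}\big(\|Q(t)\|_{\mathcal H}+\|\nabla V(t)\|_{H^1}\big)\lesssim\varepsilon .$$
*There is $Q_+\in\mathfrak S^2$ such that, as $t\to\infty$,*
$$\|Q(t)-e^{it\Delta}Q_+e^{-it\Delta}-Q_{\rm pl}(t)\|_{\mathfrak S^2}+\|\nabla(V-V_{\rm pl})(t)\|_{H^1}\to0. \tag{1.2}$$

1. *In the thermal case $V_{\rm pl}=0$ and $Q_{\rm pl}=0$.*
2. *In the cold case there is $a\in L^2$, with $\hat a$ supported in $|k|\le\kappa$, such that*
$$V_{\rm pl}=2\operatorname{Re}\,e^{-it\omega}a,\qquad Q_{\rm pl}=\frac{f(\eta)-f(\xi)}{\omega-E}\,e^{-it\omega}a+\text{adjoint}.$$

*In both cases $\|V(t)\|_{L^\infty}\to0$, and $e^{-it\Delta}Q(t)e^{it\Delta}\to Q_+$ in every Schatten class $\mathfrak S^p$ with $p>2$.*

**Admissible data.** The condition on $V_0$ expresses charge neutrality. No symmetry is assumed.

For example, let $\gamma_0=e^{i\delta A}\gamma_fe^{-i\delta A}$, where $A$ is self-adjoint with a Schwartz kernel or is a real Schwartz function. Then $\widehat{\rho(Q_0)}$ is smooth and vanishes at $0$, so $\hat V_0,\hat V_1=O(\delta/|k|)$ and $\varepsilon=O(\delta)$. In the cold case one may also take the mixed states $\gamma_f+\delta(|u\rangle\langle u|-|v\rangle\langle v|)$, with normalized $\hat u,\hat v\in C_c^\infty$ supported outside and inside the Fermi ball respectively. Section 8 shows that the plasmon in (1.2) can be nonzero.

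The theorem gives no decay rates. Its constants are not uniform in Planck's constant, so it does not settle the classical problem.

**Method.** We write (1.1) as a quadratic system for Hilbert–Schmidt waves. Conservation of momentum removes the low-frequency Coulomb singularity. We then prove that the response of the gas to a plasmon is the sum of a particle wave and a vector-valued plasmon. All interactions reduce to one trilinear estimate, proved by averaging over rotations.

Several ideas come from earlier work:

* The block identity used in the cold case is standard; see [FLLS].
* Square roots of density matrices were used in [CLS], and vector-valued waves in [CS].
* Spherically averaged Strichartz estimates were used for the Zakharov system in [GLNW].
* The threshold and the convexity of $\omega$ appear in [NY1] for smooth equilibria.

Constants below depend only on $f$, $g$ and $\beta$.

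## 2. Reformulation

Let $V$ be real, with $V\in L^2_{\rm loc}L^\infty$ and $\nabla V\in L^2_{\rm loc}H^1$. In the cold case assume also $V\in L^2_{\rm loc}L^2$. Put
$$h+Z=U_V(h+Z_0)U_V^*,\qquad X=U_VX_0e^{-it\Delta},\qquad m=h(\eta)-h(\xi).$$
Then
$$(i\partial_t-E)Z=mV+[V,Z],\qquad (i\partial_t-E)X=VX. \tag{2.1}$$
Multiplication by $V(t)$ is bounded on $H^1$, so Duhamel iteration gives $Z,X\in C([0,\infty);\mathcal H)$. Define

* cold case: $\ell=|m|$ and $C=\frac12\{1-2h,\;Z^2+XX^*\}$, an anticommutator;
* thermal case: $\ell=h(\xi)+h(\eta)$ and $C=Z^2$.

In both cases
$$Q=\ell Z+C,\qquad \ell m=f(\eta)-f(\xi). \tag{2.2}$$
In the thermal case this is just $\gamma=(h+Z)^2$. In the cold case $h$ is a projection and $\ell Z$ is the off-diagonal part of $Z=Q$. The identity $\gamma-\gamma^2=XX^*$ reads
$$(1-h)Z(1-h)-hZh=Z^2+XX^*,$$
so $C$ is the diagonal part.

Write $A_x\in L^2$ for the row $A(x,\cdot)$ of the position kernel, so that $\rho(AB^*)(x)=\langle A_x,B_x\rangle$. With $\hat k=k/|k|$, put
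$$q=\Big(1-\frac{iE}{|k|}\Big)^2=1-2i\hat k\cdot(\xi+\eta)-4(\hat k\cdot\xi)(\hat k\cdot\eta)-|k|^2 .$$
Then $\Pi\rho(qC)$ is a finite sum of bounded Fourier multipliers applied to terms
$$\langle(\partial^\alpha A)_x,(\partial^{\alpha'}B)_x\rangle,\qquad |\alpha|,|\alpha'|\le1, \tag{2.3}$$
where $A,B$ are among $Z$, $X$, $(1-2h)Z$ and $(1-2h)X$.

Apply Cauchy–Schwarz in $\eta$ to $\ell Z$, and Hölder and Sobolev to $C$. This gives
$$\|\rho(Q)\|_{H^{1/2}}+\||k|^{-1}\rho(EQ)\|_{H^{-1/2}}+\|\Pi\rho(qQ)\|_{L^2}\lesssim\|Z\|_{\mathcal H}+\|Z\|_{\mathcal H}^2+\|X\|_{\mathcal H}^2, \tag{2.4}$$
together with the corresponding bounds for differences.

The local conservation laws for mass and momentum give, with $\rho=\rho(Q)$,
$$\partial_t\rho=-i\rho(EQ),\qquad \partial_t^2\rho=-\rho(E^2Q)+2\operatorname{div}\big((\rho_0+\rho)\nabla V\big). \tag{2.5}$$
To justify them, write $\gamma=\sum|u_n\rangle\langle u_n|$, where $u_n=U_V\gamma_0^{1/2}e_n$ and $(e_n)$ is an orthonormal basis. Each $u_n$ is an $H^1$ solution and satisfies the usual conservation laws in distributions. By (2.2), $\sum(|u_n|^2+|\nabla u_n|^2)$ is bounded in $L^1+L^\infty$, locally in time. We may therefore sum.

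Put
$$\omega_p^2=2g\rho_0,\qquad \mathcal M(V)=2\Delta^{-1}\partial_i\partial_l(\partial_iV\partial_lV)-|\nabla V|^2 .$$
Then $\Delta\mathcal M(V)=2\operatorname{div}(\Delta V\,\nabla V)$.

**Lemma 1.** *The potential $V$ is a solution if and only if $-\Delta(1-\Pi)V=g(1-\Pi)\rho$ and*
$$\big((\partial_t+|k|)^2+\omega_p^2\big)\Pi V=\Pi\big(g\rho(qQ)+\mathcal M(V)\big),\qquad (\Pi V,\partial_t\Pi V)(0)=(\Pi V_0,\Pi V_1). \tag{2.6}$$
*Solutions are unique.*

*Proof.* By (2.5), the Poisson equation implies (2.6).

Conversely, the two equations and (2.4) give $V\in C([0,\infty);H^2)$. The defect $\zeta=g\rho+\Delta V$ equals $\Pi\zeta$, has zero Cauchy data, and satisfies
$$(\partial_t+|k|)^2\zeta=2\Pi\operatorname{div}(\zeta\nabla V).$$
The right side has $L^2$ norm $\lesssim\|\zeta\|_2\|\nabla V\|_2$. Gronwall's lemma gives $\zeta=0$.

For two solutions on a bounded interval, (2.1) bounds the differences of $Z$ and $X$ by $C\int_0^t\|V-V'\|_{H^2}$. Then (2.4), (2.6) and the high-frequency equation give the same bound for $\|(V-V')(t)\|_{H^2}$. Hence $V=V'$. ∎

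Equation (2.6) contains no negative power of $|k|$.

## 3. The dielectric function

In this section $k$ stands for $|k|$. The image of the measure $(2\pi)^{-3}(f(\eta)-f(\xi))\,d\eta$ under $\eta\mapsto E$ has the odd density
$$s_k(E)=\frac1{16\pi^2k}\int_{u_-^2}^{u_+^2}f_0(y)\,dy,\qquad u_\pm=\frac{E\pm k^2}{2k}.$$
It satisfies $Es_k\ge0$ and $\int Es_k\,dE=2k^2\rho_0$. Define
$$D(z,k)=1+\frac g{k^2}\int\frac{s_k(E)}{E-z}\,dE=1+\frac g{k^2}\int_0^\infty\frac{2Es_k(E)}{E^2-z^2}\,dE,\qquad G=\frac1{(k-iz)^2D}. \tag{3.1}$$
The second formula shows that $D\ne0$ for $\operatorname{Im}z>0$. On the real axis, $\operatorname{Im}D=\pi gk^{-2}s_k$ and $D(-\tau)=\overline{D(\tau)}$.

In the cold case put $e(k)=k^2+2k$ and $K=\kappa+1$. For $j\ge2$ let
$$S_j=\{2^{-j}<|k-\kappa|\le2^{1-j}\},$$
and let $S_1$ be the rest of frequency space. In the thermal case there is one set, $S_1=\mathbb R^3$. Write $\Pi_j=\mathbf 1_{S_j}(k)$.

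**Lemma 2.** *There are functions $\omega(k)$ and $\Gamma(k)\ge0$ with the following properties.*

(i) *$\omega(0)=\omega_p$, the function $\omega-ck^2$ is convex and nondecreasing on $[0,\infty)$ for some $c>0$, and $\omega'\lesssim k$.*

(ii) *$|D|\gtrsim1$ for $k\ge K$ and $\operatorname{Im}z\ge0$.*

(iii) *Let $p(z)$ be a polynomial of degree at most two, with coefficients bounded in $k$. For almost every $k\le K$,*
$$pG=\sum_\pm\frac{r_\pm(k)}{z\mp\omega+i\Gamma}+G_c,$$
*where $|r_\pm|\lesssim1$ and $G_c(\cdot,k)$ is bounded and analytic in the upper half-plane.*

(iv) *In the cold case $\Gamma=0$, and $r_\pm=0$ for $k>\kappa$. On $S_j\cap\{k\le K\}$,*
$$\omega-e\gtrsim2^{-2j},\qquad |s_k(E)|\lesssim(\omega-|E|)_+,\qquad |G_c(\tau)|\lesssim\min\Big(2^{6j},\ j+\frac j{||\tau|-\omega|}\Big).$$

(v) *In the thermal case $\omega$ is smooth and even, $|G_c|\lesssim1$, and $\Gamma\simeq k^{-3}e^{-\omega^2/(4\theta k^2)}$ for $k\le K$.*

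### Proof in the cold case

For $E\ge0$,
$$s_k(E)=(16\pi^2k)^{-1}\min\{E,(1-u_-^2)_+\}.$$
Thus $|s_k|\lesssim\min(1,k^{-1})$, and $s_k$ has Lipschitz constant $O(k^{-2})$. Its support lies in $|E|\le e(k)$ and has measure $O(k)$.

It follows that $D$ is continuous up to the real axis, with modulus of continuity $y\log(1/y)$ in $\tau$, locally uniformly in $k>0$. Also $D\to1$ uniformly as $k\to\infty$. If $|\tau|<e(k)$, then either $\operatorname{Im}D\neq0$ or $D>1$.

*The threshold.* For $\tau\ge e(k)$, direct computation gives
$$D=1-\omega_p^2\Big\langle\frac1{AB}\Big\rangle,\qquad A=\tau-2ku-k^2,\quad B=\tau-2ku+k^2,$$
where $\langle\cdot\rangle$ is the average against $\frac34(1-u^2)\,du$ on $[-1,1]$. In particular
$$D(e(k),k)=1-\frac{3\omega_p^2}{16k^2}\int_{-1}^1\frac{1+u}{1-u+k}\,du .$$
This function increases from $-\infty$ to $1$ with positive derivative. Let $\kappa$ be its zero.

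By (3.1), $D$ increases to $1$ on $\tau>e(k)$, and there
$$\partial_\tau(\tau^2D)\ge2\tau. \tag{3.2}$$
Compactness now gives (ii). For $k<\kappa$ there is exactly one zero $\omega(k)>e(k)$. For small $\delta=\kappa-k$, (3.2) and the modulus of continuity give
$$\delta/\log(1/\delta)\lesssim\omega-e\lesssim\delta .$$
For $k\ge\kappa$ define $\omega=e(k)+k-\kappa$.

*Convexity.* By the implicit function theorem, $\omega$ is smooth on $[0,\kappa)$ and extends evenly, with $\omega(0)=\omega_p$. Differentiate $\langle1/(AB)\rangle=\omega_p^{-2}$ along $\tau=\omega(k)$. One derivative shows that $\omega'$ is a weighted mean of the numbers $2u\pm2k$, so $\omega'\le e'$. Two derivatives give
$$\omega''\Big\langle\frac{A+B}{A^2B^2}\Big\rangle=\Big\langle\frac1{AB}\Big[\Big(\frac{A'}A+\frac{B'}B\Big)^2+\Big(\frac{A'}A\Big)^2+\Big(\frac{B'}B\Big)^2+\frac{4k^2}{AB}\Big]\Big\rangle .$$
Hence $\omega''\gtrsim k^2$ and $\omega''(0)>0$. The slope jumps upward at $\kappa$, so (i) follows.

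The first bound in (iv) is now clear. The second follows from $|s_k|\lesssim1\lesssim\omega-e$ for small $k$, and from the Lipschitz bound otherwise.

*A lower bound.* We claim that for $\tau\ge0$ and $k\in S_j$ with $k\le K$,
$$(k^2+\tau^2)|D|\gtrsim j^{-1}(1+\tau)|\tau-\omega|. \tag{3.3}$$
For $\tau\ge e(k)$ this follows from (3.2), even without the factor $j^{-1}$. When $k>\kappa$ we also use $D(e(k),k)\gtrsim k-\kappa$.

Now let $y=e(k)-\tau>0$. Near $(e(\kappa),\kappa)$ we have $|\operatorname{Im}D|\gtrsim y$ and $|D|\ge c|k-\kappa|-Cy\log(1/y)$. Therefore $|D|\gtrsim(y+|k-\kappa|)/j$, which suffices. By compactness, it remains to treat small $k$. It is enough to show that
$$\chi(\tau)=\int\frac{s_k(E)}{E-\tau-i0}\,dE$$
is bounded away from zero for $0\le\tau\le e(k)$. There are three ranges.

* Let $\tau\le ck$. The function $s_k/E$ equals its maximum $(16\pi^2k)^{-1}$ on $|E|\le k$. Hence $\chi(0)\gtrsim1$ and $|\chi(\tau)-\chi(0)|\lesssim\tau/k$.
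* If $ck\le\tau\le2k-k^2$, then $\operatorname{Im}\chi\gtrsim1$.
* Let $|\tau-2k|\le k^2$. The interval $0\le E\le\tau-2k^2$ contributes at most $-c\log(1/k)$ to $\operatorname{Re}\chi$. The rest contributes $O(1)$, by the size and Lipschitz bounds.

This proves (3.3).

*Removing the poles.* For $k<\kappa$ let $r_\pm$ be the residues of $pG$ at $\pm\omega$. They are bounded by (3.2). On $|\tau-\omega|\le c2^{-2j}$, the function $H=1/G$ satisfies $|H|\gtrsim|\tau-\omega|$. By (3.1) and the bound on $\omega-e$, it also satisfies $|H''|\lesssim2^{6j}$. Taylor's formula gives $|G_c|\lesssim2^{6j}$ there. All the remaining bounds follow from (3.3). ∎

### Proof in the thermal case

Let $\check f(|x|)=(2\pi)^{-3}\int e^{ix\cdot\xi}f\,d\xi$. Then
$$D=1+k^{-2}\int_0^\infty e^{izy/k}\,b(y,k)\,dy,\qquad b=2g\,\check f(2y)\,\frac{\sin ky}k .$$
The function $b$ is odd and Schwartz in $y$, and smooth and even in $k$. Moreover $\partial_yb(0,k)=\omega_p^2$ and $\partial_y^3b(0,0)<0$.

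We have $\operatorname{Im}D\ne0$ for $\tau\ne0$, and $D(0,k)>1$. Since $D\to1$ as $|z|+k\to\infty$ with $k\ge K$, statement (ii) holds for every $K>0$. We take $K$ small.

Put $v=\tau/k$. For large $|v|$, integration by parts gives $\tau^2D=\tau^2-\omega_p^2+O(v^{-2})$. For bounded $v$, the function $k^2D$ converges uniformly as $k\to0$. Its limit is positive at $v=0$ and has imaginary part $cvf_0(v^2/4)$. Hence $|G|\lesssim\langle\tau\rangle^{-2}$ outside small neighbourhoods of $\pm\omega_p$.

Near $(\omega_p,0)$, repeated integration by parts shows that $D$ is smooth in $(\tau,k)$, has only even powers of $k$ in its Taylor series, and satisfies
$$D=1-\omega_p^2\tau^{-2}-c_fk^2\tau^{-4}+O(k^4),\qquad c_f>0 .$$
Also $\operatorname{Im}D\simeq k^{-3}e^{-\tau^2/(4\theta k^2)}$ there. Let $\omega_1(k)$ be the zero of $\operatorname{Re}D$ near $\omega_p$, and define
$$\omega-i\Gamma=\omega_1-D(\omega_1)/\partial_\tau D(\omega_1).$$
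The derivative $\partial_\tau D(\omega_1)$ is close to $2/\omega_p$. Hence
$$\Gamma\simeq\operatorname{Im}D(\omega_1),\qquad \omega=\omega_1+O(\Gamma),\qquad |\tau-\omega+i\Gamma|\gtrsim|\tau-\omega_1|.$$
The expansion
$$D(\tau)=\partial_\tau D(\omega_1)(\tau-\omega+i\Gamma)+O(|\tau-\omega_1|^2)$$
now proves (iii) and (v). Finally $\omega''(0)>0$, so we can extend $\omega$ smoothly beyond $K$ so that (i) holds. ∎

## 4. Function spaces

For $A=E$ or $A=\pm\omega$, let $\mathsf V_A$ be the space of Hilbert-valued functions $u$ on $\mathbb R$ whose *profile* $v=e^{itA}u$ is right-continuous and satisfies
$$\|u\|_{\mathsf V_A}^2=\sup_t\|v(t)\|^2+\sup_{t_0<t_1<\cdots}\sum_n\|v(t_{n+1})-v(t_n)\|^2<\infty .$$
This is the space $V^2$ of [HHK]. Let $u^{\le\mu}$ be obtained by smoothly truncating the profile to time frequencies in $[-\mu,\mu]$, and put $u^{>\mu}=u-u^{\le\mu}$. We use the following facts.

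**(V1)** Profiles have limits at $\pm\infty$. Bounded symbols, time translations and restriction to time intervals act boundedly.

**(V2)** An $L^a_tY$ estimate for free waves $e^{-itA}u_0$, with $a>2$ and $Y$ a normed space, extends to $\mathsf V_A$. This is the embedding $V^2\subset U^a$ of [HHK, §2].

**(V3)** $\|u^{\le\mu}\|_{\mathsf V_A}+\mu^{1/2}\|u^{>\mu}\|_{L^2}+\mu^{-1/2}\|(i\partial_t-A)u^{\le\mu}\|_{L^2}\lesssim\|u\|_{\mathsf V_A}$. This follows from $\|v(\cdot+y)-v\|_{L^2}^2\le|y|\,\|u\|^2_{\mathsf V_A}$.

**(V4)** $\|u\|_{\mathsf V_A}^2\lesssim\mu\|u\|_{L^2}^2+\mu^{-1}\|(i\partial_t-A)u\|_{L^2}^2$. To see this, treat intervals shorter and longer than $1/\mu$ separately.

**(V5)** The $\mathsf V_A$ norm of $\mathbf 1_{t\ge0}\int_0^te^{-i(t-s)A}F\,ds$ is at most $C\sup|\int_0^T\langle F,B\rangle\,dt|$. The supremum is over $T$ and over $B=e^{-itA}\sum b_n\mathbf 1_{[t_n,t_{n+1})}$ with $\sum\|b_n\|^2\le1$. Such $B$ are bounded in $\mathsf V_A$. This is $\ell^2$ duality.

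We now define the spaces.

* **Plasmons.** $\mathcal P=\mathcal P_++\mathcal P_-$, where $\mathcal P_\pm$ consists of the functions $W=\Pi W$ with norm $\|W\|_{\mathsf V_{\pm\omega}}+\|\Gamma^{1/2}W\|_{L^2_{t,x}}$.
* **Damped fields.** $\mathcal C=L^2_tH^1$ in the cold case, and $\mathcal C=L^2_t(\dot H^{1/2}\cap\dot H^1)$ in the thermal case.
* **Operator-valued plasmons.** $\mathcal D=\mathcal D_++\mathcal D_-$, where $\mathcal D_\pm$ consists of the operators $Z=\Pi Z$ with norm $\|dZ\|_{\mathsf V_{\pm\omega}}$, and
$$d=|k|^{-1/3}\big(|\xi|+|\xi|^{-1}+|\eta|+|\eta|^{-1}\big).$$

Finally set
$$\mathcal V=\mathcal C+\mathcal P,\qquad \mathcal Z=\mathsf V_E+\mathcal D,\qquad \mathcal W=\Pi L^2_{t,x}+\mathcal P,\qquad \mathcal Y=L^2_t\dot H^{1/2}+|k|\mathcal P .$$
Then $\mathcal W\subset\mathcal V$ and $\mathcal Z\subset L^\infty_t\mathfrak S^2$, and $\mathcal Z$ is invariant under adjoints. For sources vanishing for $t<0$ we write
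$$\|F\|_{Y^*}=\sup_T\sup_{\|B\|_Y\le1}\Big|\int_0^T\langle F,B\rangle\,dt\Big| .$$

## 5. Trilinear estimates

Let $\|u\|_{a,b}$ be the norm of $L^a_tL^b(r^2dr)L^2(\mathbb S^2)$. For an operator $A$ we apply it to the function $\|A_x\|$. If $b\ge2$, this norm is dominated by that of $L^a_tL^b_x$. Call $(a,b)$ *admissible* if
$$2<a<\infty,\qquad 0<\frac1b<\frac12-\frac4{9a},$$
and put $\sigma=\frac32-\frac2a-\frac3b$.

The next estimate is of the type proved in [GLNW]. We give a proof that needs no upper bound on $\omega''$, because $\omega$ is singular at $\kappa$.

**Lemma 3.** *Let $\Phi(k)$ be $\omega(|k|)$ or $|k|^2$. Let $\hat u_0$ be supported in a subset of $\{\lambda\le|k|<2\lambda\}$ of measure at most $\delta$. For admissible $(a,b)$ and all small $c\ge0$,*
$$\|e^{\pm it\Phi}u_0\|_{a,b}\lesssim\lambda^\sigma(\delta/\lambda^3)^c\|u_0\|_2 .$$

*Proof.* The convexity and derivative bounds in Lemma 2(i) are invariant under $\Phi\mapsto\lambda^{-2}\Phi(\lambda\,\cdot)$. So take $\lambda=1$ and $\|u_0\|_2=1$, and let $u=e^{-it\Phi}u_0$.

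Split $\hat u_0$ into cones on which some $|\partial_i\Phi|\gtrsim1$. Plancherel bounds each piece in $L^\infty_{x_i}L^2_{t,x'}$. Hence
$$\int_{\mathbb R}\int_{|x|\le R}|u|^2\,dx\,dt\lesssim R. \tag{5.1}$$
Let $M(t,r)^2=\int_{|x|=r}|u|^2\,dS$. We claim that for large $R$,
$$\|M\|_{L^2_tL^\infty(R\le r\le2R)}\lesssim R^{3/8}. \tag{5.2}$$

Tile $\mathbb R\times\{R\le|x|\le2R\}$ by space-time cubes $I$ of side $L=R^{1/2}$. Choose translates $\psi_I$ of a Schwartz function at scale $L$, with $|\psi_I|\ge1$ on $I$ and Fourier support in a ball of radius $O(1/L)$.

The function $u_I=\psi_Iu$ has Fourier support within $O(1/L)$ of the characteristic surface. It is therefore a superposition of modulated free waves, whose $L^2$ norms have integral $\lesssim L^{-1/2}\|u_I\|_{L^2_{t,x}}$. Uniform convexity and van der Corput's lemma give the one-dimensional $L^4_tL^\infty_{x_1}$ Strichartz estimate, uniformly in the transverse frequency. Thus, in any orthonormal coordinates,
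$$\|(u_I,\partial_1u_I)\|_{L^4_tL^\infty_{x_1}L^2_{x'}}\lesssim L^{-1/2}\|u_I\|_{L^2_{t,x}} .$$

Take the $x_1$ axis through the spatial centre of $I$. Inside $I$, the sphere $|x|=r$ is a graph of bounded slope contained in $|x_1-r|\lesssim L^2/R=1$. Sobolev's inequality in $x_1$ and Hölder's inequality in $t$ give
$$\int\sup_r\int_{|x|=r}\mathbf 1_I|u|^2\,dS\,dt\lesssim L^{-1/2}\|u_I\|^2_{L^2_{t,x}} .$$
Since $\sum_I|\psi_I|^2\lesssim\langle x/R\rangle^{-4}$, estimate (5.1) gives $\sum_I\|u_I\|^2_{L^2}\lesssim R$. This proves (5.2).

Interpolating (5.1) and (5.2), the region $r\sim R$ contributes $O(R^{9/(4b)-5/8})$ to $\|u\|_{2,b}$. Bounded $r$ is handled by (5.1) and Sobolev's inequality. Hence $\|u\|_{2,b}\lesssim1$ for $b>18/5$.

Bernstein's inequality gives $\|u\|_{\infty,b}\lesssim1$ for $b\ge2$, and interpolation gives all admissible pairs. The admissible set is open, so we can interpolate once more with $\|u\|_{\infty,\infty}\lesssim\delta^{1/2}$. ∎

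We use the following admissible pairs.

| $(a,b)$ | $(\frac73,\frac{10}3)$ | $(7,\frac52)$ | $(4,\frac{10}3)$ | $(4,\frac{14}5)$ | $(4,3)$ |
|---|---|---|---|---|---|
| $\sigma$ | $-\frac9{35}$ | $\frac1{70}$ | $\frac1{10}$ | $-\frac1{14}$ | $0$ |

For $\lambda\in2^{\mathbb Z}$, let $u_\lambda$ be the restriction to $|k|\in[\lambda,2\lambda)$ if $u$ is a function, and to $|\xi|\in[\lambda,2\lambda)$ if $u$ is an operator. For the pairs in the table and some $c>0$,
$$\|\Pi_ju_\lambda\|_{a,b}\lesssim2^{-cj}\lambda^\sigma(1+\lambda^{-1/100})\|u\|\qquad\text{for }u\in\mathcal P\text{ or }u\in\mathsf V_E, \tag{5.3}$$
$$\|\Pi_jZ_\lambda\|_{a,b}\lesssim2^{-cj}\min(\lambda,\lambda^{-1})\|Z\|_{\mathcal D}. \tag{5.4}$$

For (5.3), use Lemma 3 and (V2), noting that $|S_j|\lesssim2^{-j}$ for $j\ge2$. For operators, apply the lemma at fixed $\eta$ and use Minkowski's inequality.

For (5.4), the variable $\xi=\eta+k$ differs from $k$ by a translation at fixed $\eta$, which does not affect absolute values in $x$. Decompose into pieces $|k|\sim\nu\lesssim1$. On each piece $d^{-1}\lesssim\nu^{1/3}\min(\lambda,\lambda^{-1})$. The sum over $\nu$ converges because $\frac13>\frac9{35}+\frac1{100}$.

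Summing over $j$ gives (5.3) and (5.4) without $\Pi_j$. The ordinary Strichartz estimate and (V2) also give $\mathsf V_E\subset L^4_tL^3_x$. In the thermal case they give $\mathcal P\subset L^4_tL^3_x$, since $\omega(|k|)$ is smooth with positive definite Hessian.

**Proposition 4.** *Consider the following integrals over $[0,T]\times\mathbb R^3$:*

(a) $\int V\langle Z_x,Z'_x\rangle$, *with $V\in\mathcal V$ and $Z,Z'\in\mathcal Z$;*

(b) $\int\big((1-\partial_t)^{-1}W\big)\,\partial_iV\,\partial_lV'$, *with $W\in\mathcal W$ and $\langle k\rangle V,\langle k\rangle V'\in\mathcal V$;*

(c) *in the thermal case,* $\int WVY$, *with $W\in\mathcal P$, $V\in\mathcal V$ and $Y\in\mathcal Y$.*

*Each is bounded, uniformly in $T$, by a constant times the product of the three norms, provided one factor, which may be chosen freely, is measured with two angular derivatives. If any factor lies in the range of $\Pi_j$, the bound gains a factor $2^{-cj}$.*

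*Proof.* **Averaging.** Rotate the chosen factor by $R\in SO(3)$, and call the resulting integral $J(R)$. For fixed $T$ this is a continuous function of $R$, by the ordinary Strichartz, Bernstein and Hölder inequalities. Its derivatives are obtained by applying $\Omega$ to the chosen factor. Since $H^2(SO(3))\subset L^\infty$, it suffices to bound $\|J\|_{L^2(dR)}$ by the three norms without angular derivatives.

The $L^2(dR)$ norm of $u(R^{-1}x)$ is the spherical $L^2$ mean of $u$. Cauchy–Schwarz on the sphere for the other two factors therefore gives
$$\|J\|_{L^2(dR)}\lesssim\prod_{i=1}^3\|u_i\|_{a_i,b_i}\qquad\text{if}\quad\sum\frac1{a_i}=\sum\frac1{b_i}=1. \tag{5.5}$$
Decompose each factor according to its sum space. The gain $2^{-cj}$ will always come from (5.3), from (5.4), or from Bernstein's inequality on $S_j$ with an exponent $b\ge\frac52$.

**Three waves.** Suppose that all three factors lie in $\mathcal P$, $\mathsf V_E$ or $\mathcal D$. A dyadic term vanishes unless its two largest frequencies are comparable. Use $(\frac73,\frac{10}3)$ for these two factors and $(7,\frac52)$ for the third. The resulting coefficient is
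$$\lambda_{\max}^{-18/35}\,\lambda_{\min}^{1/70}\,(1+\lambda_{\max}^{-1/50})(1+\lambda_{\min}^{-1/100}).$$
It is summable over $\lambda_{\max}\ge c_0$, for any $c_0>0$.

A factor in $\mathcal D$ or in $|k|\mathcal P$ gains at least $\lambda_{\max}^{9/10}$ when $\lambda_{\max}\le1$. In that case the full sum converges. This settles the three-wave terms in (b) and (c), and those in (a) that contain a factor in $\mathcal D$.

There remains (a) with $V\in\mathcal P_\pm$, $Z,Z'\in\mathsf V_E$ and $\lambda_{\max}\le c_0$. Absorb $\mathbf 1_{[0,T)}$ into $V$. Take $\mu=\omega_p/10$ and $4c_0^2\le\mu$.

The time frequencies of $V^{\le\mu}$ have size at least $9\mu$. Those of $\langle Z^{\le\mu}_x,Z'^{\le\mu}_x\rangle$ have size at most $3\mu$, because the terms $|\eta|^2$ cancel. So the integral of their product vanishes.

Each of the other terms has a factor $u^{>\mu}$. By (V3) and Bernstein's inequality, applied at fixed $\eta$ for operators,
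$$\|\Pi_ju_\lambda^{>\mu}\|_{2,5/2}\lesssim\min(\lambda^3,2^{-j})^{1/10}\|u\| .$$
Use $(4,\frac{10}3)$ for the other two factors. Every factor now carries a positive power of its frequency, so the sum converges.

**The rest of (a).** Let $V\in\mathcal C$. In the thermal case use $(2,3),(4,3),(4,3)$. In the cold case use $(4,\frac{10}3)$ for the parts of $Z,Z'$ with $|\xi|<1$, and $(4,\frac{14}5)$ for their other parts. Then $V$ is needed in $(2,b)$ with $\frac52\le b\le\frac72$, which is controlled by $L^2_tH^1$.

**The rest of (b).** Each gradient is the sum of a term in $L^2_tH^1$ and a plasmon. The operator $(1-\partial_t)^{-1}$ preserves $\mathcal P$ and maps $\Pi L^2_{t,x}$ into $L^a_tL^b_x$ for all $a,b\ge2$.

If both gradients are in $L^2_tH^1$, use $(\infty,3),(2,3),(2,3)$. If exactly one is, put it in $(2,\frac52)$. If neither is, put the first factor in $(2,\frac52)$. In these last two cases, put the other two factors in $(4,\frac{10}3)$.

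**The rest of (c).** If $V\in\mathcal C$ and $Y\in L^2_t\dot H^{1/2}$, use $(\infty,2),(2,6),(2,3)$. Otherwise put the two plasmons in $(4,3)$ and the remaining factor in $(2,3)$. ∎

## 6. Linear estimates

For a symbol $n$, let $\nu_n(k,E)$ be the density of the image of $|n(\eta+k,\eta)|^2d\eta$ under $\eta\mapsto E$. It equals $(2|k|)^{-1}$ times the integral of $|n|^2$ over a plane. Let $B[n,W]$ be the solution of
$$(i\partial_t-E)B=nW,\qquad B(t_0)=0 .$$
All bounds below are uniform in $t_0$. Plancherel in time, on each interval of a partition, gives
$$\|B[n,W]\|_{\mathsf V_E}^2\lesssim\iint\sup_E\nu_n(k,E)\,|\hat W(t,k)|^2\,dk\,dt. \tag{6.1}$$

**Lemma 5 (response to a plasmon).** *Suppose that, on $|k|\le K$, we have $|n|\lesssim\ell$ in the cold case, or $|n|\lesssim\langle\xi\rangle|E|\ell$ in the thermal case. If $W=\Pi_jW$, then*
$$\|B[n,W]\|_{\mathcal Z}\lesssim j^2\|W\|_{\mathcal P}.$$

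*Proof.* By symmetry take $W\in\mathcal P_+$. In both cases $\nu_n\lesssim1$, so (6.1) and (V3) handle $W^{>1}$.

For the rest we split $n=n_1+n_2$, with $n_2$ supported away from $E=\omega$, and put $n'=n_2/(\omega-E)$. Then
$$(i\partial_t-E)(n'W)=n_2W+n'(i\partial_t-\omega)W .$$
Consequently
$$B[n,W]=n'W+B[n_1,W]-B[n',(i\partial_t-\omega)W]-e^{-i(t-t_0)E}n'W(t_0). \tag{6.2}$$
We put the first term in $\mathcal D_+$ and the others in $\mathsf V_E$. The last term is controlled by the first.

*Cold case.* Choose a dyadic $\mu_0\simeq2^{-2j}$ smaller than $\omega-e$ on $S_j$. Split $W^{\le1}$ into $W^{\le\mu_0}$ and the $O(j)$ pieces $W^{\le\mu}-W^{\le\mu/2}$, for dyadic $\mu_0<\mu\le1$. For the piece at scale $\mu$, take $n_1=n\mathbf 1_{|\omega-E|\le\mu}$. For the first piece, $n_1=0$.

Since $\nu_n\lesssim|s_k|$, Lemma 2(iv) gives $\nu_{n_1}\lesssim\mu$ and $\nu_{n'}\lesssim\mu^{-1}$. By (6.1) and (V3), the two middle terms of (6.2) are $O(\|W\|_{\mathcal P_+})$.

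For the first term it suffices to show that $\int d^2|n'|^2\,d\eta\lesssim j$.

* For small $|k|$, the support of $\ell$ has measure $O(|k|)$. On it $|\xi|,|\eta|\simeq1$ and $\omega-E\gtrsim1$. The integral is $O(|k|^{1/3})$.
* For $|k|\gtrsim1$ and $\min(|\xi|,|\eta|)\le\frac12$, we have $\omega-|E|\ge|k|$. The singularities of $d^2$ are integrable, so this region contributes $O(1)$.
* Elsewhere $d\lesssim1$, and the contribution is $\lesssim\int_{-e}^{e}(\omega-|E|)^{-1}dE\lesssim j$.

Summing over the $O(j)$ pieces proves the claim.

*Thermal case.* Apply (6.2) to $W^{\le1}$, with $n_1=n\mathbf 1_{|\omega-E|\le|k|^2}$. On the support of $n_1$ we have $u_\pm^2=\omega^2/(4|k|^2)+O(1)$. Integrating $\langle\xi\rangle^2(f(\xi)+f(\eta))$ over the plane gives
$$\nu_{n_1}\lesssim|k|^{-3}e^{-\omega^2/(4\theta|k|^2)}\simeq\Gamma .$$
So $B[n_1,W^{\le1}]$ is controlled by $\|\Gamma^{1/2}W\|_{L^2_{t,x}}$.

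Where $|E|\le\omega_p/2$, we have $|n'|\lesssim|k|\langle\xi\rangle^2\ell$. Where $|E|>\omega_p/2$, we have $|\xi|,|\eta|\gtrsim1/|k|$, and the Gaussian decay of $\ell$ absorbs the factor $|\omega-E|^{-1}\le|k|^{-2}$. Hence $\nu_{n'}\lesssim1$ and $\int d^2|n'|^2\,d\eta\lesssim1$. This finishes the proof. ∎

We use the Laplace transform $\int_0^\infty e^{izt}(\cdot)\,dt$. By Lemma 2 and the Paley–Wiener theorem, $(1-\Pi)D^{-1}$ and $\Pi pG$ define causal convolution operators.

**Lemma 6 (the field equation).** *Let $F=\Pi\Pi_jF$ vanish for $t<0$, and let $p$ be as in Lemma 2. Then*
$$\|pGF\|_{\mathcal V}\lesssim j^2\|F\|_{\mathcal W^*}. \tag{6.3}$$
*In the thermal case we also have, with $\partial_tF$ taken on $t>0$,*
$$\|GF\|_{\mathcal V}\lesssim\|F\|_{\mathcal C}+\|F(0)\|_2+\|\partial_tF\|_{\mathcal P^*}. \tag{6.4}$$

*Proof.* For (6.3), normalize $\|F\|_{\mathcal W^*}=1$. Then $\|F\|_{L^2_{t,x}}\lesssim1$.

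*Cold case.* The pole terms are bounded in $\mathcal P$ by (V5). By (V4) and duality, the part of $F$ with $||\tau|-\omega|\le\mu$ has $L^2$ norm $O(\mu^{1/2})$. Now apply Lemma 2(iv) and (V4) to $G_cF$.

* The part with $||\tau|-\omega|\le2^{-6j}$ has $\mathcal P$ norm $O(1)$.
* Each of the $O(j)$ dyadic parts with $2^{-6j}<||\tau|-\omega|\le1$ has $\mathcal P$ norm $O(j)$.
* The remaining part has $L^2_{t,x}$ norm $O(j)$.

*Thermal case.* Since $G_c$ is bounded, only the poles matter. Let $\phi=e^{it\omega}F$ and $v(t)=\int_0^te^{-\Gamma(t-s)}\phi(s)\,ds$. We show that
$$\|e^{-it\omega}v\|_{\mathcal P_+}\lesssim\|F\|_{\mathcal P^*}. \tag{6.5}$$
By causality we may truncate $F$ to a bounded time interval.

For $\psi\in L^2_{t,x}$ we have $\int\langle\Gamma^{1/2}v,\psi\rangle=\int\langle\phi,w\rangle$, where
$$w(s)=\int_s^\infty e^{-\Gamma(t-s)}\Gamma^{1/2}\psi(t)\,dt .$$
For each $k$, Young's inequality gives $\Gamma^{1/2}\|w\|_{L^2_t}+\Gamma^{-1/2}\|w'\|_{L^2_t}\lesssim\|\psi\|_{L^2_t}$. Apply (V4) with $\mu=\Gamma(k)$ and integrate in $k$. This gives $\|e^{-it\omega}w\|_{\mathcal P_+}\lesssim\|\psi\|_{L^2}$, which bounds $\Gamma^{1/2}v$.

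For a step function $b=\sum b_n\mathbf 1_{[t_n,t_{n+1})}$,
$$\sum_n\langle v(t_{n+1})-v(t_n),b_n\rangle=\int\langle\phi,w\rangle,\qquad w(s)=\int_0^\infty\Gamma e^{-\Gamma y}\big(b(s)-b(s+y)\big)\,dy .$$
For each $k$, the squared 2-variation norm of $w$ is $O(\sum|\hat b_n(k)|^2)$. So is $\Gamma\|w\|^2_{L^2_t}$, by the translation bound in (V3). Integrating in $k$ bounds $e^{-it\omega}w$ in $\mathcal P_+$. This proves (6.5), and hence (6.3).

For (6.4), put $z_\pm=\pm\omega-i\Gamma$ and write
$$\frac1{z-z_\pm}=\frac1{z_\pm}\Big(\frac z{z-z_\pm}-1\Big).$$
Multiplication by $z$ turns $F$ into $i(\partial_tF+F(0)\delta_0)$. Apply (6.5) to $\partial_tF$. The remaining wave $\mathbf 1_{t\ge0}e^{-itz_\pm}F(0)$ has $\mathcal P$ norm $\lesssim\|F(0)\|_2$. ∎

## 7. Global existence

In the thermal case put $Y_\alpha(Z)=\rho(\eta^\alpha h(\eta)Z)$. Consider triples $(Z,X,V)$ vanishing for $t<0$, with $Z$ self-adjoint and $V$ real. They form a Banach space with norm
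$$M=\|\langle\xi\rangle Z\|_{\mathcal Z,3}+\|\langle\xi\rangle X\|_{\mathcal Z,3}+\|\langle k\rangle V\|_{\mathcal V,3}+\sum_{|\alpha|\le2}\|Y_\alpha(Z)\|_{\mathcal Y,3}.$$
The last sum is omitted in the cold case.

### The map

Given a triple, put $N=[V,Z]$ and define $C$ as in Section 2. Let $Z^\flat$ and $X'$ solve
$$(i\partial_t-E)Z^\flat=N,\quad Z^\flat(0)=Z_0,\qquad (i\partial_t-E)X'=VX,\quad X'(0)=X_0 .$$
The sources belong to $L^1_{\rm loc}\mathcal H$. Define
$$(1-\Pi)V'=g|k|^{-2}D^{-1}(1-\Pi)\rho(\ell Z^\flat+C), \tag{7.1}$$
$$\Pi V'=G\Pi\Big(g\rho(q\ell Z^\flat)+g\rho(qC)+\mathcal M(V)+\big(V_1+(2|k|-iz)V_0\big)\delta_0\Big), \tag{7.2}$$
and $Z'=Z^\flat+B[m,V']$, with $t_0=0$. This map preserves self-adjointness and reality.

A fixed point satisfies (2.1). By (2.2), the Laplace transform of $\rho(\ell B[m,V])$ is that of $V$ multiplied by $\int s_k(z-E)^{-1}dE$. Thus (7.1) is the high-frequency Poisson equation.

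The moments $\int s_k=0$ and $\int Es_k=2|k|^2\rho_0$ give
$$(|k|-iz)^2+\omega_p^2-g\int\frac{q\,s_k(E)}{z-E}\,dE=(|k|-iz)^2D. \tag{7.3}$$
Thus (7.2) is (2.6). By Lemma 1, a fixed point is a solution.

We prove that the output has norm
$$M'\lesssim\varepsilon+M^2. \tag{7.4}$$

All the operations are covariant under rotations, and rotations mix the $Y_\alpha$ linearly. When at most three angular derivatives fall on a product, one factor receives at most one. That factor supplies the two extra derivatives required by Proposition 4. We therefore omit $\Omega$ from the notation.

**Step 1: particle sources.** Write $\langle\xi\rangle$ as a combination of $1$ and the $\xi_i$ with bounded coefficients, and use the Leibniz rule. We have
$$\langle VZ,B\rangle=\int V\langle Z_x,B_x\rangle\,dx,\qquad \langle ZV,B\rangle=\int V\langle(B^*)_x,(Z^*)_x\rangle\,dx .$$
Proposition 4(a) gives
$$\|\Pi_j\langle\xi\rangle N\|_{\mathcal Z^*}+\|\Pi_j\langle\xi\rangle(VX)\|_{\mathcal Z^*}\lesssim2^{-cj}M^2. \tag{7.5}$$
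By (V5), $\langle\xi\rangle Z^\flat$ and $\langle\xi\rangle X'$ are $O(\varepsilon+M^2)$ in $\mathsf V_E$.

Take $c\le\beta$ and put $\varepsilon_j=2^{-cj}(\varepsilon+M^2)$. The weight $\varpi$ makes the $\Pi_j$ parts of $Z_0$, $\Pi V_0$ and $\Pi V_1$ of size $O(\varepsilon_j)$.

We estimate densities of $Z^\flat$ by duality. If $B=B[\bar n,W]$ with $t_0=T$, then
$$\int_0^T\langle\rho(nZ^\flat),W\rangle\,dt=\int_0^T\langle N,B\rangle\,dt+i\langle Z_0,B(0)\rangle. \tag{7.6}$$
For $W=\Pi_jW$, the right side is $O(\varepsilon_j\|\langle\xi\rangle^{-1}B\|_{\mathcal Z})$.

**Step 2: the high-frequency field.** For $|k|>K$ we have $\nu_\ell\lesssim1$. So (7.6) and (6.1) bound $(1-\Pi)\rho(\ell Z^\flat)$ in $L^2_{t,x}$.

Every $W\in(1-\Pi)L^2_{t,x}$ is the divergence of a field in $\mathcal C$. Integration by parts and Proposition 4(a) therefore bound $(1-\Pi)\rho(C)$ in $L^2_{t,x}$. By Lemma 2(ii),
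$$\|(1-\Pi)V'\|_{L^2_tH^2}\lesssim\varepsilon+M^2 .$$

**Step 3: the low-frequency field.** We claim that
$$\|\Pi_j\Pi V'\|_{\mathcal V}\lesssim j^4\varepsilon_j. \tag{7.7}$$
Three terms in (7.2) are handled directly by (6.3).

* For $\rho(qC)$, use (2.3) and Proposition 4(a).
* Write $G\mathcal M=(1-iz)G\,(1+\partial_t)^{-1}\mathcal M$ and use Proposition 4(b). The Riesz transforms in $\mathcal M$ move to the test function.
* For the data, write $\delta_0=(1-iz)(\mathbf 1_{t\ge0}e^{-t})$ and use $L^1_tL^2\cap L^2_{t,x}\subset\mathcal W^*$.

It remains to treat $F=\Pi\rho(q\ell Z^\flat)$.

In the cold case $|q\ell|\lesssim\ell$ on $|k|\le K$. Hence (7.6), (6.1) and Lemma 5 give $\|\Pi_jF\|_{\mathcal W^*}\lesssim j^2\varepsilon_j$. Now (6.3) proves (7.7).

In the thermal case we use (6.4). Since $\nu_{q\ell}\lesssim|k|^{-1}$, (7.6) and (6.1) give $\|F\|_{\mathcal C}\lesssim\varepsilon+M^2$. Also $\|F(0)\|_2\lesssim\varepsilon$, and
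$$i\partial_tF=\Pi\rho(Eq\ell Z^\flat)+\Pi\rho(q\ell N).$$
Because $|q|\lesssim\langle\xi\rangle^2$, the symbol $\langle\xi\rangle^{-1}Eq\ell$ satisfies the hypothesis of Lemma 5. So (7.6) bounds the first term in $\mathcal P^*$.

For the second term, write
$$\ell N=2h(\eta)(VZ)-2h(\xi)(ZV)-m(VZ+ZV).$$
We have $\int d^2|qm|^2\,d\eta\lesssim1$, so $\|\bar qmW\|_{\mathcal D}\lesssim\|W\|_{\mathcal P}$. Proposition 4(a) then handles the last summand.

The symbol $q$ is a polynomial of degree two in $\eta$, with coefficients that are bounded functions of $k$. The same is true with $\xi$ in place of $\eta$. Moreover
$$\rho\big(\eta^\alpha h(\eta)(VZ)\big)=VY_\alpha(Z),\qquad \rho\big(\xi^\alpha h(\xi)(ZV)\big)=V\,\overline{Y_\alpha(Z)} .$$
Proposition 4(c) bounds these in $\mathcal P^*$ by $CM^2$. This proves (7.7).

**Step 4: the response of the gas.** We have $\nu_{\langle\xi\rangle m}\lesssim\langle k\rangle^2$ in the cold case, and $\nu_{\langle\xi\rangle m}\lesssim|k|\langle k\rangle$ in the thermal case. So (6.1) handles the $\mathcal C$ part of $V'$.

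The symbol $\langle\xi\rangle m$ also satisfies the hypothesis of Lemma 5, since $|m|\lesssim|E|\ell$ in the thermal case. Therefore
$$\|\langle\xi\rangle B[m,V']\|_{\mathcal Z}\lesssim\sum_jj^6\varepsilon_j\lesssim\varepsilon+M^2 .$$

**Step 5: the $\mathcal Y$ norms (thermal case).** By (7.6) and (6.1), $Y_\alpha(Z^\flat)$ is $O(\varepsilon+M^2)$ in $L^2_t\dot H^{1/2}$.

The function $Y_\alpha(B[m,V'])$ is the causal time convolution of $V'$ with
$$b_\alpha(t,k)=-i(2\pi)^{-3}\int\eta^\alpha h(\eta)\,m(\eta+k,\eta)\,e^{-itE}\,d\eta .$$
Integration by parts in $\eta$ gives $|b_\alpha|\lesssim\min(1,|k|)\langle tk\rangle^{-4}$. Hence its Laplace transform $\chi_\alpha(\tau,k)$ is bounded. This handles the $\mathcal C$ part of $V'$. It also handles $W^{>\mu}$, where $W\in\mathcal P_\pm$ is a plasmon part of $V'$ and $\mu=\omega_p/4$.

For $|k|\le K$ we have $|\partial_t^nb_\alpha|\lesssim|k|^{1+n}\langle tk\rangle^{-4}$. Integration by parts in $t$ gives
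$$|\chi_\alpha|+|\partial_\tau\chi_\alpha|\lesssim|k|\qquad\text{for }|\tau|\ge\omega_p/2 .$$
Thus $\chi_\alpha(\pm\omega,k)W^{\le\mu}\in|k|\mathcal P$. The remaining multiplier is $O(|\tau\mp\omega|)$, so (V3) puts its contribution in $\Pi L^2_{t,x}\subset\mathcal Y$.

This proves (7.4). The map is the sum of a term linear in the data and a quadratic term, and the same estimates bound the associated bilinear map. For small $\varepsilon$ it is therefore a contraction on a ball of radius $C\varepsilon$. Together with Lemma 1, this proves existence, uniqueness and $\sup_t\|Q(t)\|_{\mathcal H}\lesssim\varepsilon$.

## 8. Asymptotics

**The field.** The construction gives $V=V_c+V_++V_-$, with $V_c\in\mathcal C$, $V_\pm\in\mathcal P_\pm$ and $V_-=\overline{V_+}$. By (V1), $e^{it\omega}V_+(t)$ converges in $L^2$ to some $a$.

In the thermal case $\Gamma>0$ and $\Gamma^{1/2}V_+\in L^2_{t,x}$, so $a=0$. In the cold case, the pieces produced by $G_c$ in Lemma 6 lie in $L^2_{t,x}$ for each $j$, so their profiles tend to zero. The pole terms are supported in $|k|\le\kappa$, and hence so is $\hat a$.

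Thus $\nabla(V-V_{\rm pl})$ is the sum of a function in $L^2_{t,x}$ and a bounded $L^2_x$-valued function tending to zero. By (2.4), (2.5) and the Poisson equation, it is uniformly Lipschitz in time with values in $H^{-1/2}$. It is therefore $O(\varepsilon)$ in $H^{-1/2}$ and tends to zero there.

Its high frequencies are $O(\varepsilon)$ in $H^{3/2}$, again by (2.4). Interpolation gives the bound and the convergence in $H^1$.

**The operator.** We have $Z=Z^\flat+B[m,V]$. The $\mathsf V_E$ part has a convergent profile, with limit $Z_+$. The $\mathcal D$ part is an absolutely convergent sum of the first terms in (6.2).

In the thermal case these terms tend to zero, because $a=0$. So $e^{itE}Z\to Z_+$ in $\mathfrak S^2$, and (1.2) holds with $Q_+=\ell Z_++Z_+^2$.

In the cold case, the pieces $W^{\le\mu}-W^{\le\mu/2}$ have zero limit. For $W=\Pi_jV_+$, the piece $W^{\le\mu_0}$ has limiting profile $\Pi_ja$, and its symbol is $n'=m/(\omega-E)$. Summing over $j$ and over both signs gives $Q_{\rm pl}$. Since $Q=Z$, (1.2) holds with $Q_+=Z_+$.

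**Dispersion of the plasmon.** Approximate $\hat a$ by smooth functions supported in $0<|k|<\kappa$. Stationary phase and Bernstein's inequality give $\|V_{\rm pl}(t)\|_\infty\to0$. Since $\|u\|_\infty\lesssim\|\nabla u\|_{H^1}$ for $u\in H^2$, it follows that $\|V(t)\|_\infty\to0$.

Likewise, approximate the kernel $m\hat a/(\omega-E)$ in $L^2(dk\,d\eta)$ by finite sums $\sum\hat a_n(k)b_n(\eta)$, with $b_n$ bounded. Each term evolves into an operator of norm $\lesssim\|e^{-it\omega}a_n\|_\infty\|b_n\|_\infty$. Hence $Q_{\rm pl}(t)\to0$ in operator norm. It is bounded in $\mathfrak S^2$, so it tends to zero in $\mathfrak S^p$ for every $p>2$. The theorem is proved. ∎

**The plasmon can be nonzero.** In the cold case take $\gamma_0=e^{i\delta\phi}\gamma_fe^{-i\delta\phi}$, with $\phi$ real and Schwartz. Then
$$Z_0=i\delta m\phi+O(\delta^2),\qquad X_0=0,\qquad V_0=0,\qquad V_1=\delta\omega_p^2\phi .$$
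By (7.2) and (7.3), the part of $\Pi V$ linear in $\delta$ has Laplace transform $\delta(1-D^{-1})\Pi\hat\phi$. Taking the residue at $\omega$, and using (7.4) for the remainder,
$$\hat a=\frac{i\delta\,\hat\phi\,\mathbf 1_{|k|<\kappa}}{\partial_\tau D(\omega,k)}+O_{L^2}(\delta^2).$$
Suppose $\hat\phi$ does not vanish identically on $|k|<\kappa$ and $\delta\ne0$ is small. Then $a\ne0$, and the electric energy does not tend to zero. So the plasmon term in (1.2) cannot be dropped.
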